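# The classification of simply connected 8-manifolds with even homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify closed simply connected 8-manifolds with vanishing odd homology and a chosen basis of cohomology, in the smooth and PL categories. There is no restriction on the Betti numbers, the cup product or $w_2$. The manifolds with a given cohomology ring and given characteristic classes form a torsor under an abelian group, which we give by generators and relations.

## 1. Results

An *E-manifold* is a closed, oriented, simply connected, smooth or PL 8-manifold whose odd integral homology vanishes. A *system of invariants* $Z=(V,P,\delta,\gamma,w,p_1)$ consists of:

- finitely generated free abelian groups $V$ and $P$;
- a homomorphism $\delta\colon S^2V\to P$ and a unimodular symmetric form $\gamma$ on $P$;
- elements $w\in V/2V$ and $p_1\in P$.

We write $xx'$ for $\delta(xx')$ and $y\cdot y'$ for $\gamma(y,y')$. Let $r$ be the rank of $V$ and $\sigma$ the signature of $\gamma$.

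A *$Z$-manifold* is an E-manifold $M$ with identifications $H^2(M)=V$ and $H^4(M)=P$ under which its cup product, intersection form, $w_2$ and $p_1$ are the given ones. These are the based manifolds of Schmitt [Sch]. Let $\mathcal M(Z)$ and $\mathcal M^{PL}(Z)$ be the sets of smooth and PL $Z$-manifolds, up to isomorphisms preserving the orientation and the identifications. As in [Sch], unbased manifolds correspond to orbits of $\operatorname{Aut}(Z)$. Since $H^3(M;\mathbb Z/2)=0$, the PL classification is also the classification up to homeomorphism. We write $\Sigma$ for the exotic 8-sphere.

### Previous results

- For $V=0$, Wall [W] classified the manifolds up to connected sum with $\Sigma$. Crowley, Nagy, Senger and Zhang showed that $M\#\Sigma\not\cong M$ exactly when $8\mid p_1$; see [N2, SZ].
- Schmitt's main theorem [Sch, Theorem 2.4] concerns the case $w=0$, $\delta=0$, which it describes in terms of a group of framed links. The relations among the invariants of a spin E-manifold are credited there to Müller.
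- Nagy [N1] showed that the manifolds with $P=0$ form a group $\theta(r,w)$, which acts on E-manifolds by connected sum along the 2-skeleton. He computed
$$\theta(r,0)\cong\mathbb Z^{6\binom{r+2}5}\oplus(\mathbb Z/2)^{1+3r+5\binom r2+6\binom r3+2\binom r4}.\tag{1}$$
He also found the rank of $\theta(r,w)$ and classified the orbits up to finite ambiguity. He conjectured that, for fixed $w$, the stabilisers depend only on the cohomology ring and $p_1$. (Formula (1) is quoted, in equivalent form, from [NN]. The rest of this summary of the thesis is from memory, and no proof below depends on it.)
- Nagy and Nordström [NN] detected $\theta(r,0)\otimes\mathbb Q$ by a Massey tensor.
- Building on Kreck [Kr], Nagy [N2] reduced the smooth classification to a bordism problem.
- Crowley and Nagy [CN] classified complete intersections of complex dimension 4 and conjectured the values of their inertia groups.

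We solve the bordism problem for every $Z$.

### The group $G(Z)$

Fix a lift $c\in V$ of $w$, and let $L_c$ denote the complex line bundle with first Chern class $c$. On a $Z$-manifold, $TM-L_c$ is spin. We may therefore assume that
$$p_1=c^2+2p\quad\text{with } p\in P.$$

Put $H=V^*$. For $h,k\in H$, define $h^{[2]},hk\in(S^2V)^*$ by
$$h^{[2]}(xy)=x(h)y(h),\qquad hk=(h+k)^{[2]}-h^{[2]}-k^{[2]}.$$
Set
$$\Lambda=(S^2V)^*\oplus\mathbb Ze,\qquad j\colon P^*\to\Lambda,\quad j(\varphi)=\varphi\circ\delta+\varphi(p)e,\qquad A_Z=\operatorname{coker}j .$$
We use the same symbols for elements of $\Lambda$ and their images in $A_Z$.

For an abelian group $A$, let $J(A)$ be the abelian group generated by symbols $[h;a,b]$ and $q(a)$, for $h\in H$ and $a,b\in A$, subject to the following relations:

- $[h;a,b]$ is additive in each variable;
- $2q(a)=0$, and $\{a,b\}:=q(a+b)-q(a)-q(b)$ is additive in each variable;
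- $[h;a,b]+[h;b,a]=c(h)\{a,b\}$.

The element $\ell_h(a):=[h;a,a]+c(h)q(a)$ is additive in $h$ and in $a$, and $2\ell_h(a)=c(h)\{a,a\}$.

**Definition.** $G(Z)$ is the quotient of $J(A_Z)$ by the following relations, for all $h,k\in H$ and $a\in A_Z$:
$$
\begin{aligned}
&\text{(R0)}&& q(e)=0,\\
&\text{(R1)}&& \{e,a\}=\{a,a\},\\
&\text{(R2)}&& [h;e,a]=\ell_h(a),\\
&\text{(R3)}&& [h;h^{[2]},a]=c(h)\{a,a\},\\
&\text{(R4)}&& [k;h^{[2]},a]+[h;hk,a]=\{hk,a\}+c(h)\ell_k(a)+c(k)\ell_h(a).
\end{aligned}
$$

**Theorem A.** *Let $Z$ be a system of invariants with $p_1=c^2+2p$.*

**(i)** *$\mathcal M^{PL}(Z)$ is nonempty if and only if (E1)–(E3) hold. $\mathcal M(Z)$ is nonempty if and only if (E1)–(E4) hold.*

- (E1) *$x_1x_2\cdot x_3x_4$ is symmetric in $x_1,\dots,x_4\in V$.*
- (E2) *$y\cdot y\equiv(p+c^2)\cdot y \pmod 2$ for all $y\in P$.*
- (E3) *$s\cdot s\equiv p\cdot s\pmod{24}$ for all $s=x^2+cx$ with $x\in V$.*
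- (E4) *$3p\cdot p-4p\cdot c^2-c^2\cdot c^2\equiv3\sigma\pmod{672}$.*

**(ii)** *If $\mathcal M(Z)$ is nonempty, then $G(Z)$ acts on it freely and transitively. The element $\{e,e\}$ acts by $M\mapsto M\#\Sigma$.*

**(iii)** *If $\mathcal M^{PL}(Z)$ is nonempty, then $G(Z)/\langle\{e,e\}\rangle$ acts on it freely and transitively.*

Parts (ii) and (iii) are the main new result. Part (i) extends the known spin relations and is included to complete the classification.

Let $Z_0$ be the system with the same $V$ and $w$ as $Z$, and with $P=0$. The first corollary settles the orbit and stabiliser problems.

**Corollary B.** *We have $\theta(r,w)\cong G(Z_0)$. This group acts transitively on each nonempty $\mathcal M(Z)$. Every stabiliser is the kernel of the surjection $G(Z_0)\to G(Z)$ induced by $\Lambda\to A_Z$.*

**Corollary C.** *If $w\neq0$ and $s=r-1$, then*
$$\theta(r,w)\cong\mathbb Z^{6\binom{r+2}5}\oplus\mathbb Z/4\oplus(\mathbb Z/2)^{6s+10\binom s2+8\binom s3+2\binom s4}.$$

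**Corollary D.** *Let $V=\mathbb Zx$.*

1. *If $w\ne0$, take $c=x$. Then $G(Z)$ is cyclic, and its order is the largest $n\in\{1,2,4\}$ with $p+2x^2\in nP$. Moreover, $\{e,e\}\neq0$ if and only if $p_1\equiv5x^2\pmod 8$.*
2. *If $w=0$, take $c=0$. Then $\{e,e\}\ne0$ if and only if $p\in\mathbb Zx^2+4P$.*

*In particular, let $M$ be a complete intersection of complex dimension 4 with hyperplane class $x$. Its inertia group is trivial if and only if $M$ is spin or $p_1\equiv5x^2\pmod8$.*

The last statement is the conjecture of [CN, §1.4], where the opposite sign convention for $p_1$ is used.

Theorem A also corrects [Sch, Theorem 2.4], because even for $\delta=0$ the number of manifolds depends on $p$. There are eight based PL manifolds with the invariants of $S^2\times S^6$. For $(S^2\times S^6)\#\mathbb HP^2$ there are only two, since $e=0$ and $G(Z)=\langle q(h^{[2]})\rangle\cong\mathbb Z/2$. We use no results from [Sch].

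## 2. Preliminaries

For a space $U$ with an oriented stable bundle $\tau$, let $\Omega_*(U)$ be the bordism of manifolds $f\colon M\to U$ with a stable isomorphism $TM\cong f^*\tau$. Spaces over $U$ carry the pulled-back bundle. We write $\pi^s_*$ for reduced stable homotopy, and $K=K(\mathbb Z,3)$. We quote the following facts.

**(F1)** [BM, Mi] $\pi^s_tK(A,n)=0$ for $n<t<2n$, and
$$\pi^s_{2n}K(A,n)=A\otimes A/\langle a\otimes b-(-1)^nb\otimes a\rangle.$$
The element $a\otimes b$ is represented by $S^n\times S^n$.

**(F2)** $H_3(K),\dots,H_9(K)$ are $\mathbb Z,0,\mathbb Z/2,0,\mathbb Z/3,\mathbb Z/2,\mathbb Z/2$, and $H^9(K;\mathbb Z/2)$ has basis $\iota^3$, $Sq^4Sq^2\iota$. For $BSpin$, the groups $H_4,H_5,H_6$ are $\mathbb Z,0,\mathbb Z/2$. The nonzero ones are detected by $p=p_1/2$ and $Sq^2p$.

**(F3)** [St] For $n=0,\dots,7$, $\Omega_n^{Spin}$ is $\mathbb Z,\mathbb Z/2,\mathbb Z/2,0,\mathbb Z,0,0,0$. A generator in degree 4 has $p=\pm24$. The numbers $(p^2,\sigma)$ identify $\Omega_8^{Spin}$ with the pairs of integers congruent modulo 224. For $n\le9$, $\Omega_n^{Spin^c}$ is free, and it is zero for odd $n$.

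**(F4)** [G, CN] $\Omega_6^{String}=\mathbb Z/2$ is generated by $\nu^2$, $\Omega_7^{String}=0$, and $\operatorname{Tors}\Omega_8^{String}=\mathbb Z/2$ is generated by $\Sigma$. If $S^2$ carries the nontrivial stable bundle, then $\operatorname{Tors}\Omega_8(S^2\times BString)\cong\mathbb Z/4$ [CN, §1.3].

**(F5)** [R] $L_9(\mathbb Z)=0$. We use this in the following form. Two Lagrangians $L_0,L_1$ of an even unimodular symmetric form have a common Lagrangian complement after adding sufficiently many hyperbolic planes. In each added plane, one isotropic axis is added to $L_0$ and the other to $L_1$.

Let $F\to B\to U$ be a fibration with $U$ simply connected. Filtering by skeleta of $U$ gives a spectral sequence
$$E^2_{s,t}=H_s(U;\pi_t^sF)\Longrightarrow\Omega_{s+t+1}(U,B).\tag{2}$$
There is also a version relative to a subcomplex of $U$.

The *form* of a class $[M,f]\in\Omega_8(U)$ is the pairing $(y,y')\mapsto\langle f^*(yy'),[M]\rangle$ on $H^4(U)$. For $N$ finitely generated and free, (2) and (F1) give an exact sequence
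$$S^2N\to\ker\big(\Omega_8(U\times K(N,4))\to\Omega_8(U)\big)\to H_4(U;N)\to0.\tag{3}$$
The second map is cap product with the fundamental class of $K(N,4)$. The image of $nm\in S^2N$ has form $n\otimes m+m\otimes n$. Thus the form identifies $S^2N$ with the even symmetric forms on $N^*$.

Let $BT=K(H,2)$. Let $X=BT\times BSpin$, equipped with the sum of $L_c$ and the universal spin bundle. Then $H_4(X)=\Lambda$, where $e\in H_4(BSpin)$ satisfies $p(e)=1$.

**Lemma 1.** *Classes in $\Omega_8(X)$ are determined by their form and signature. The map $\Omega_9^{Spin}\to\Omega_9(X)$ is onto.*

*Proof.* Over $BSO$, the space $X$ depends only on $w$. If $w\ne0$, choose $c$ primitive. Then $\Omega_*(X)=\Omega_*^{Spin^c}(BT^{r-1})$. If $w=0$, use inductively
$$\Omega_n^{Spin}(BT^r)=\Omega_n^{Spin}(BT^{r-1})\oplus\Omega_{n-2}^{Spin^c}(BT^{r-1}).$$
By (F3), for $n\le9$ the group $\Omega_n^{Spin^c}(BT^k)$ is free, and it is zero for odd $n$. This proves the second claim and shows that $\Omega_8(X)$ is torsion free. Finally, $H^8(X;\mathbb Q)$ is spanned by the $L$-class and products of classes of degree 4. ∎

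## 3. Reduction to bordism

This section uses Kreck's modified surgery [Kr]. In the smooth category, injectivity in Proposition 2 also follows from [N2, Theorem 1.2].

Put $X'=X\times K(P^*,4)$. Let $B$ be the homotopy fibre of the map $\kappa'\colon X'\to K(\Lambda,4)$ given on $H_4(X')=\Lambda\oplus P^*$ by $(\lambda,\varphi)\mapsto\lambda-j\varphi$.

The pair $(X',B)$ is 3-connected, with $H_4(X',B)=\Lambda$ and $H_5(X',B)=0$. So $B$ is simply connected and
$$H_2(B)=H,\qquad H_3(B)=0,\qquad H_4(B)=P^*.$$
The cup product $S^2H^2(B)\to H^4(B)=P$ is $\delta$, and the universal class $p$ pulls back to the given element $p\in P$.

The identifications on a $Z$-manifold $M$ determine a unique $X'$-structure, and $\kappa'$ pulls back to zero on $M$. The structure lifts to $B$, uniquely because $H^3(M;\Lambda)=0$. This defines $[M]\in\Omega_8(B)$.

In the PL category, replace $BSpin$ by $BSpinPL$ to obtain $B^{PL}$. Since $PL/O$ is 6-connected, the statements above are unchanged.

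**Proposition 2.** *The map $M\mapsto[M]$ is a bijection from $\mathcal M(Z)$ to the set of classes in $\Omega_8(B)$ with form $\gamma$ and signature $\sigma$. The same holds in the PL category.*

*Proof.* By surgery below the middle dimension, represent such a class by a 4-connected map $f\colon Q\to B$. Then $Q$ is an E-manifold.

The group $C=\ker(H_4(Q)\to H_4(B))$ is Poincaré dual to the orthogonal complement of the unimodular sublattice $f^*P$. So $C$ is unimodular of signature zero. It is even, because the Wu class $v_4=p+c^2$ comes from $B$. Hence it is hyperbolic.

Every element of $C$ comes from $\pi_5(f)\cong H_5(f)$. A basis of any Lagrangian $L\subset C$ is therefore represented by disjoint embedded 4-spheres that are null-homotopic in $B$. Their normal bundles are stably trivial with Euler number zero, hence trivial. Surgery on them over $B$ gives a manifold $Q_L$ with $H_4(Q_L)=L^\perp/L\cong H_4(B)$ and unchanged lower homology. This is a $Z$-manifold, which proves surjectivity.

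For injectivity, let $W$ be a $B$-bordism between $Z$-manifolds $M_0$ and $M_1$. Make $W\to B$ 4-connected. Then $H_k(W,M_i)=0$ for $k\le3$, so $W$ has a handle decomposition with only 4- and 5-handles. Let $Q$ be the middle level. The half $W_i$ between $Q$ and $M_i$ is obtained from $Q$ by attaching some number $k_i$ of 5-handles. In particular $Q\to B$ is 4-connected.

Dually, $W_i$ is obtained from $M_i$ by attaching $k_i$ 4-handles. So $H_5(W_i)=0$, and $H_4(W_i)$ is free of rank $\operatorname{rk}P+k_i$. The exact sequence
$$0\to\mathbb Z^{k_i}\to H_4(Q)\to H_4(W_i)\to0$$
shows that the attaching spheres in $Q$ form a basis of a Lagrangian $L_i\subset C$.

Introducing cancelling pairs of handles stabilises $(C;L_0,L_1)$ as in (F5). We may thus choose a Lagrangian $L$ complementary to both $L_i$. The union of $W_i$ and the trace of the surgery on $L$ has unimodular incidence matrix between its 4- and 5-handles. It is therefore an $h$-cobordism over $B$. Hence $M_0\cong Q_L\cong M_1$ as $Z$-manifolds. ∎

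Let $T\subset\Omega_8(B)$ be the subgroup of classes with zero form and zero signature. By Proposition 2, it acts freely and transitively on $\mathcal M(Z)$ whenever that set is nonempty. Let $B_Z$ be the homotopy fibre of the map $X\to K(A_Z,4)$ given by $\Lambda\to A_Z$.

**Lemma 3.** *The natural map $B\to B_Z$ induces an isomorphism $T\cong\ker(\Omega_8(B_Z)\to\Omega_8(X))$.*

*Proof.* Let $N=\ker j$. A splitting $P^*\cong N\oplus\operatorname{im}j$ gives $B\simeq B_Z\times K(N,4)$ over $X$, and $H_4(B_Z)=\operatorname{im}j$ is free. By (3), the form detects the kernel of the split surjection $\Omega_8(B)\to\Omega_8(B_Z)$. So $T$ is isomorphic to the group of classes in $\Omega_8(B_Z)$ with zero form and signature. Since $H^4(X;\mathbb Q)\to H^4(B_Z;\mathbb Q)$ is onto, Lemma 1 identifies this group with the stated kernel. ∎

**Remark 4.** The $B_Z$-structure of a $Z$-manifold depends only on the identification of $H^2$. By Lemma 3, automorphisms of $Z$ that are the identity on $V$ therefore act trivially on $\mathcal M(Z)$.

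## 4. The generators

Let $Y$ be a wedge of 2-spheres with $H_2(Y)=H$, carrying the stable bundle with $w_2=w$. Put
$$\mathcal J(A)=\ker\big(\Omega_8(Y\times K(A,3))\to\Omega_8(Y)\big)=\widetilde E_8(K(A,3)),$$
where $E$ is the Thom spectrum representing $\Omega_*(Y)$. We will identify $\mathcal J(A)$ with $J(A)$.

**Lemma 5.** *$\pi_7^sK=0$ and $|\pi_8^sK|\le4$.*

*Proof.* Use the Atiyah–Hirzebruch spectral sequence $\widetilde H_s(K;\pi_t^s)$ and (F2). In total degree 7, the $E^2$-term has order 12. By (F1), differentials from this degree must reduce $E^2_{3,3}=\mathbb Z/24$ to a group of order at most 2. So nothing survives in degree 7.

In total degree 8, the nonzero terms are $E^2_{5,3}$, $E^2_{6,2}$ and $E^2_{8,0}$, each of order 2. The generator of $H_9(K)$ is torsion, so it pairs trivially with the integral class $\iota^3$. It therefore pairs nontrivially with $Sq^4Sq^2\iota$, and is not stably spherical. Hence it supports a nonzero differential. ∎

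Lemma 5 gives an exact sequence
$$0\to\pi_8^sK\to\mathcal J(\mathbb Z)\to H\otimes\pi_6^sK=H/2H\to0.\tag{4}$$

Stably, $K^n$ is a wedge of smash powers of $K$, and $K^{\wedge3}$ is 8-connected. Thus $\mathcal J(\mathbb Z^n)$ is the sum of $n$ copies of $\mathcal J(\mathbb Z)$ and $\binom n2$ copies of the *cross term* $\widetilde E_8(K\wedge K)$.

By (F1), the fibre of $\Sigma^\infty K\to\Sigma^3H\mathbb Z$ is 5-connected. Replacing the second factor of $K\wedge K$ by $\Sigma^3H\mathbb Z$ gives $\pi_7^s(K\wedge K)=H_4(K)=0$. Hence
$$\pi_7^sK(A,3)=0\quad\text{for }A\text{ free}.\tag{5}$$
The same replacement gives
$$\widetilde E_8(K\wedge K)\cong\widetilde H_5(Y_+\wedge K)\cong H\oplus\mathbb Z/2 .$$
The two coordinates are the characteristic numbers $x\iota_1\iota_2$, for $x\in H^*$, and $(Sq^2\iota_1)\iota_2$.

For $a,b\in A$, define $[h;a,b]$ and $\{a,b\}$ in $\mathcal J(A)$ to be the images of $(h,0)$ and $(0,1)$ under $(a,b)\colon\mathbb Z^2\to A$. They are additive in $a$ and $b$ because $\widetilde E_8(K^{\wedge3})=0$.

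We have $\iota_1\iota_2=-\iota_2\iota_1$. On a closed oriented 8-manifold, Wu's formula gives
$$(Sq^2\iota_1)\iota_2+\iota_1Sq^2\iota_2=w_2\iota_1\iota_2.$$
Therefore $\{a,b\}=\{b,a\}$ and
$$[h;a,b]+[h;b,a]=c(h)\{a,b\}.\tag{6}$$
In (4), the element $\{1,1\}$ lies in $\pi_8^sK$, and $[h;1,1]$ maps to $h \bmod 2$.

Regard $K$ as the fibre of $BString\to BSpin$, where $BString$ is the homotopy fibre of $p$.

**Lemma 6.** *The map $\pi_8^sK\to\Omega_8^{String}$ sends $\{1,1\}$ to $\Sigma$. Its kernel is $\{0,q\}$ for an element $q$ on which $\iota Sq^2\iota$ is nonzero. In particular, $\pi_8^sK\cong(\mathbb Z/2)^2$ with basis $q,\{1,1\}$.*

*Proof.* Take $Y=S^2$ with $w\neq0$, and let $h$ generate $H$. Sequence (4) maps to
$$0\to\Omega_8^{String}\to\Omega_8(S^2\times BString)\to\Omega_6^{String}\to0 .$$
The image of $[h;1,1]$ is torsion and projects to $[S^3\times S^3]=\nu^2$. By (F4) it generates $\mathbb Z/4$, so its double is $\Sigma$. By (6), $2[h;1,1]=\{1,1\}$.

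The number $\iota Sq^2\iota$ vanishes on $\{1,1\}$, by Wu's formula above. It is nonzero on the framed manifold $SU(3)$. Since $\{1,1\}$ has order 2, Lemma 5 gives the remaining claims. ∎

Define $q(a)\in\mathcal J(A)$ as the image of $q$ under $a\colon\mathbb Z\to A$. The cross term of $q((1,1))\in\mathcal J(\mathbb Z^2)$ has coordinates $(0,1)$ by Lemma 6. Thus $q(a+b)=q(a)+q(b)+\{a,b\}$.

We have constructed a homomorphism $J(A)\to\mathcal J(A)$. It is natural in $A$ and for maps of $Y$ covered by oriented bundle maps.

**Proposition 7.** *This homomorphism is an isomorphism for every finitely generated $A$.*

*Proof.* For $A=\mathbb Z$, it is onto by (4) and Lemma 6. The target has order $2^{r+2}$, and the presentation shows that $|J(\mathbb Z)|\le2^{r+2}$.

Next let $A$ be free with basis $a_i$. Then $J(A)$ is generated by the groups $J(\mathbb Za_i)$ and the elements $[h;a_i,a_k]$ and $\{a_i,a_k\}$ with $i<k$. These match the summands of $\mathcal J(A)$ described above, so the map is an isomorphism.

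In general, choose a free resolution $0\to F_1\to F_0\to A\to0$, and let $A_\bullet$ be the associated simplicial abelian group. Then $K(A,3)\simeq|K(A_\bullet,3)|$, and there is a spectral sequence
$$\pi_s\widetilde E_t(K(A_\bullet,3))\Longrightarrow\widetilde E_{s+t}(K(A,3)).$$
For free $F$ and $t=3,\dots,7$, the groups $\widetilde E_t(K(F,3))$ are
$$F,\qquad 0,\qquad H\otimes F,\qquad F\otimes F/\langle a\otimes b+b\otimes a\rangle,\qquad 0.$$
Rows 3 and 5 are therefore concentrated in $s=0$.

The functor in row 6 is quadratic. Its normalised complex vanishes above degree 2 and equals the torsion-free group $F_1\otimes F_1$ in degree 2. Its homology in positive degrees is rationally zero, since $A_\bullet\otimes\mathbb Q$ is homotopy equivalent to a constant simplicial vector space. So row 6 vanishes for $s\ge2$.

It follows that $\mathcal J(A)=\pi_0\mathcal J(A_\bullet)=\pi_0J(A_\bullet)$. The last group is obtained from $J(F_0)$ by identifying symbols whose arguments agree in $A$. This is $J(A)$. ∎

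## 5. The relations

Call a space $U$ with an oriented stable bundle *admissible* if it is simply connected and of finite type, $H_2(U)$ and $H_4(U)$ are free, and $H_3(U)=H_5(U)=0$. Choose a CW model whose 3-skeleton is a wedge $Y$ of 2-spheres. In this section, $J$ is formed using $H_2(U)$ and the class $w_2$ of the bundle.

Let $\kappa\colon H_4(U)\to A$ be a homomorphism, viewed as a class in $H^4(U,Y;A)$. Let $B_\kappa\to U$ be the associated principal $K(A,3)$-fibration. Its restriction $B_Y$ to $Y$ is trivialised. Write $\hat U$ and $\hat Y$ for the mapping cylinders of $B_\kappa\to U$ and $B_Y\to Y$. Let $\bar\kappa\in H^4(\hat U,B_\kappa;A)$ be the relative fundamental class.

By Proposition 7, $\Omega_9(\hat Y,B_Y)=J(A)$. The spectral sequence (2) relative to $Y$ vanishes for $s\le3$ and for $t=4,5$. Also $H_5(U;A)=0$. Hence
$$\Omega_9(\hat U,\hat Y\cup B_\kappa)=0,\qquad\Omega_{10}(\hat U,\hat Y\cup B_\kappa)\cong H_6(U)\otimes A,$$
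where the isomorphism is cap product with $\bar\kappa$. The sequence of the triple becomes a natural exact sequence
$$\Omega_{10}(U,B_\kappa)\to H_6(U)\otimes A\xrightarrow{\ d\ }J(A)\to\Omega_9(U,B_\kappa)\to0.\tag{7}$$

We now compute $d$. For $u\in H_6(U)$, let $d_0(u)\in J(\mathbb Z)$ be $d(u\otimes1)$ in the case $A=\mathbb Z$, $\kappa=0$. Let $\sum h_\nu\otimes v_\nu\in H_2(U)\otimes H_4(U)$ be the corresponding component of the diagonal of $u$. Let $Sq^2_*u\in H_4(U)/2$ be given by the dual of $Sq^2$.

**Lemma 8.** *After a universal choice of the sign of $d$,*
$$d(u\otimes a)=\sum_\nu[h_\nu;\kappa v_\nu,a]+\{\kappa Sq^2_*u,a\}+a_*d_0(u).$$

*Proof.* By naturality, it suffices to treat $A=H_4(U)\oplus\mathbb Z$, with $\kappa$ the inclusion and $a=(0,1)$. Projecting to the two summands shows that the components of $d(u\otimes a)$ in $J(H_4(U))$ and $J(\mathbb Z)$ are $0$ and $d_0(u)$.

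To find the cross terms, project to $A=\mathbb Z^2$, with $\kappa=(k,0)$ for some $k\in H^4(U)$ and $a=(0,1)$. Here $B_Y=Y\times K\times K$. The class $\iota_2$ extends over $B_\kappa$, with coboundary $\bar\kappa_2$. The coboundary of $\iota_1$ in $H^4(B_\kappa,B_Y)$ is the pullback of $k$.

The two composite coboundaries
$$H^8(B_Y)\to H^{10}(\hat U,\hat Y\cup B_\kappa),$$
one through $H^9(\hat Y,B_Y)$ and one through $H^9(B_\kappa,B_Y)$, agree up to sign. Computing with the second, they send $x\iota_1\iota_2$ to $\pm xk\bar\kappa_2$, and $(Sq^2\iota_1)\iota_2$ to $(Sq^2k)\bar\kappa_2$. So the characteristic numbers of the cross term of $d(u\otimes a)$ are $\pm\langle xk,u\rangle$ and $\langle Sq^2k,u\rangle$. The sign depends only on conventions. ∎

Let $X^c=\mathbb CP^\infty\times BSpin$, with the sum of the universal line bundle and the universal spin bundle. Write $c$ and $p$ for their characteristic classes. For this space,
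$$J(\mathbb Z)=(\mathbb Z/4)\,\ell\oplus(\mathbb Z/2)\,q,$$
where $\ell=\ell_h(1)$ with $c(h)=1$. We have $2\ell=\{1,1\}$.

**Lemma 9.** *On $X^c$ we have $d_0(u)=-\langle\phi,u\rangle\ell$, where*
$$\phi=cp+2c^3+2Sq^2p\in H^6(X^c;\mathbb Z/4).$$
*In the last term, $2$ denotes the inclusion $\mathbb Z/2\to\mathbb Z/4$.*

*Proof.* Naturality and additivity in $a$ give $(-1)_*d_0(u)=-d_0(u)$. Since $(-1)_*\ell=-\ell$ and $(-1)_*q=q+2\ell$, it follows that $d_0(u)$ is a multiple of $\ell$.

The group $H_6(X^c)$ is generated by three classes:

- the generator $u_1$ of $H_6(BSpin)$;
- $u_2=h\times e$;
- the image $u_3$ of $[\mathbb CP^3]$ under the map classifying the hyperplane bundle $L$ and the spin bundle $4L$.

The values of $\phi$ on them are $2$, $1$ and $2+2=0$.

For $u_1$ and $u_2$, use $U=S^2\times BSpin$, $A=\mathbb Z$ and $\kappa=p$. Then $B_\kappa=S^2\times BString$. By Lemma 6 and its proof, the kernel of $J(\mathbb Z)\to\Omega_8(B_\kappa)$ is $\{0,q\}$. By (7) this kernel contains the image of $d$. Lemma 8 gives
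$$d(u_1\otimes1)=2\ell+d_0(u_1),\qquad d(u_2\otimes1)=\ell+q+d_0(u_2).$$
Hence $d_0(u_1)=2\ell$ and $d_0(u_2)=-\ell$.

For $u_3$, use $U=\mathbb CP^3$ with the bundle $5L$, and take $A=\mathbb Z$, $\kappa=0$. Stably $5L=TU\oplus\xi$, where $\xi=L\oplus\mathbb R^2$. The Euler class of $\xi$ vanishes, so there is a map from the sphere bundle $S\xi$ to $K$ that restricts to a generator on each fibre.

This map makes the disc bundle $(D\xi,S\xi)$ an element of $\Omega_{10}(U,U\times K)$. The class $\bar\kappa$ pulls back to a Thom class, so this element maps to $\pm[U]\otimes1$ in (7). By exactness, $d_0(u_3)=0$. ∎

We return to $X=BT\times BSpin$. The group $H_6(X)$ is generated by $u_1$, the classes $h\times e$, and the classes $h^{[3]}$ and $h^{[2]}k$ in the divided power algebra $H_*(BT)$. The last two are represented by $\mathbb CP^3$ and $\mathbb CP^2\times\mathbb CP^1$.

**Lemma 10.** *For $U=X$, the terms in Lemma 8 are as follows.*

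| $u$ | $\sum h_\nu\otimes v_\nu$ | $Sq^2_*u$ | $-a_*d_0(u)$ |
|---|---|---|---|
| $u_1$ | $0$ | $e$ | $\{a,a\}$ |
| $h\times e$ | $h\otimes e$ | $0$ | $\ell_h(a)$ |
| $h^{[3]}$ | $h\otimes h^{[2]}$ | $0$ | $c(h)\{a,a\}$ |
| $h^{[2]}k$ | $k\otimes h^{[2]}+h\otimes hk$ | $hk$ | $c(h)\ell_k(a)+c(k)\ell_h(a)$ |

*Proof.* The middle columns follow from the cup product, (F2), and $Sq^2(xy)=x^2y+xy^2$. For the last column we may take $a=1\in\mathbb Z$.

Each lift $c'=c+2x$ of $w$ gives a map $X\to X^c$ compatible with the bundles. It pulls back $c$ to $c'$, and $p$ to $p-2cx-2x^2$. On $J(\mathbb Z)$ it induces
$$\ell_h(1)\mapsto c'(h)\ell,\qquad\{1,1\}\mapsto2\ell,\qquad q\mapsto q.$$

These maps, taken over all $x$, are jointly injective. Indeed, suppose they all kill $\ell_h(1)+\alpha\{1,1\}+\beta q$. Then $\beta$ is even and $h\in2H$. So the element is a multiple of $\{1,1\}$, whose image is nonzero.

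The pullback of $\phi$ is
$$c'p+2(c^2x+cx^2+c^3+Sq^2p).$$
Modulo 4, its values on the four generators are
$$2,\qquad c'(h),\qquad 2c(h),\qquad 2\big(c(h)x(k)+c(k)x(h)+c(h)c(k)\big).$$
The last value equals $c(h)c'(k)+c(k)c'(h)$. Multiplied by $\ell$, these values are the images of the entries of the last column. Lemma 9 and joint injectivity finish the proof. ∎

### Proof of Theorem A(ii)

Apply (7) to $U=X$ and $\kappa\colon\Lambda\to A_Z$. By Lemmas 8 and 10, $\Omega_9(X,B_Z)$ is the quotient of $J(A_Z)$ by (R1)–(R4). By Lemmas 3 and 1,
$$T\cong\operatorname{coker}\big(\Omega_9^{Spin}\to\Omega_9(X,B_Z)\big).$$

This map factors through $\Omega_9(BSpin,BString)$, which by (7) is a quotient of $\pi_8^sK$. The image of $\Omega_9^{Spin}$ in that group is the kernel of the boundary map to $\Omega_8^{String}$. By Lemma 6, this kernel is generated by $q$.

The map $(BSpin,BString)\to(X,B_Z)$ corresponds to the homomorphism $\mathbb Z\to A_Z$ with $1\mapsto e$. So the one remaining relation is $q(e)=0$, and $T\cong G(Z)$.

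By the same naturality and Lemma 6, $[\Sigma]\in T$ corresponds to $\{e,e\}$. Since $[M\#\Sigma]=[M]+[\Sigma]$, Proposition 2 completes the proof. ∎

The relations (R1)–(R4) say that the homomorphism $d$ vanishes. So it is enough to impose them for finite generating sets of $H_6(X)$ and $A_Z$. In particular, $G(Z)$ can be computed from $Z$ by integer linear algebra.

## 6. Realisation and the PL case

**Proposition 11.** *Let $\sigma'\in\mathbb Z$. There is a class in $\Omega_8(B)$ with form $\gamma$ and signature $\sigma'$ if and only if (E1)–(E4) hold with $\sigma'$ in place of $\sigma$.*

*Proof.* Condition (E1) follows from the ring structure of cohomology, and (E2) is Wu's formula. By the signature theorem, the $Spin^c$ index $\langle e^{c/2}\hat A,[M]\rangle$ equals
$$(3p^2-4pc^2-c^4-3\sigma')/672.$$
Twisting by $L_x$ changes the index by $(s^2-ps)/24$, where $s=x^2+cx$. This proves necessity. We prove sufficiency in three steps.

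*Step 1: a class in $\Omega_8(X)$.* By (E1), the prescribed numbers on $X$ amount to a quadruple
$$(f,m,n,\sigma')\in H_8(BT)\oplus H_4(BT)\oplus\mathbb Z^2.$$
Here $f$ records the quartic products, $m(z)=p\cdot z$, and $n=p\cdot p$. Conditions (E3) and (E4) define a subgroup of such quadruples. We show that all of its elements are realised.

Use the spectral sequence $H_s(BT;\Omega_t^{Spin})\Rightarrow\Omega_{s+t}(X)$, and write $F_s$ for the filtration of $\Omega_8(X)$. The differentials $d^2$ from rows 0 and 1 are given by the dual $\partial$ of $Sq^2+c$, preceded in row 0 by reduction modulo 2 [T]. The complex $(H_*(BT;\mathbb Z/2),\partial)$ is exact in positive degrees. This is immediate for $\mathbb CP^\infty$ and follows in general from the Künneth formula.

Taking the third polarisation of (E3) shows that $f\big(xyz(x+y+z+c)\big)$ is even. That is, $\partial f=0$. The only nonzero term in total degree 7 is $E_{6,1}$, so $f$ is realised by a bordism class. Subtracting its numbers, we may assume $f=0$.

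Now (E3) says that $m(x^2+cx)\equiv0\pmod{24}$ for all $x$. By polarisation, this is equivalent to $m=12m'$ with $\partial m'=0$.

By (F3), the values of $m$ on $F_4$ are exactly the elements of $24H_4(BT)$. If $f=m=0$, then (E4) reads $n\equiv\sigma'\pmod{224}$, so the quadruple is realised in $F_0$. Together with Lemma 1, these two facts show that $m'$ modulo 2 defines an injection
$$F_6/F_4=H_6(BT;\mathbb Z/2)/\operatorname{im}\partial\ \longrightarrow\ \ker\big(\partial|_{H_4(BT;\mathbb Z/2)}\big).$$
By exactness the two groups have the same order, so this map is onto. We can therefore reduce to $f=m=0$, which has been dealt with.

*Step 2: a class in $\Omega_8(X')$.* We want a class whose form is the pullback of $\gamma$ along $H^4(X')=H^4(X)\oplus P\to H^4(B)=P$. Start with the class from Step 1. By (3), we can prescribe the pairing between $H^4(X)$ and $P$. By Wu's formula and (E2), the resulting form on $P$ differs from $\gamma$ by an even form. An element of $S^2(P^*)$ in (3) corrects this difference.

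*Step 3: lifting to $B$.* By (2), (F1) and (5), the group $\Omega_8(X',B)$ injects into $H_4(X';\Lambda)$. The image of our class there is its cap product with $\kappa'$. This is zero, because $H_4(X')$ is free and the components of $\kappa'$ lie in the radical of the form. So the class lifts to $\Omega_8(B)$. ∎

Propositions 2 and 11 prove the smooth case of Theorem A(i).

### Proof of Theorem A in the PL case

Apply (2) to the fibration $PL/O\to B\to B^{PL}$. The fibre is 6-connected, with $\pi_7=\Theta_7=\mathbb Z/28$ and $\pi_8=\Theta_8=\{0,\Sigma\}$. We obtain the exact sequence
$$\Theta_8\to\Omega_8(B)\to\Omega_8(B^{PL})\to\Theta_7,$$
whose last map is the smoothing obstruction.

Let $\mu$ be the class of the $E_8$-plumbing with its boundary coned off, with constant maps to $BT$ and $K(P^*,4)$. It has zero form and signature 8, and it maps to a generator of $\Theta_7$. So every PL class is a smooth class plus a multiple of $\mu$. This proves that (E1)–(E3) are necessary.

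Conversely, assume (E1)–(E3). Omitting dots, we have
$$3p^2-4pc^2-c^4-3\sigma=3\big((p+c^2)^2-\sigma\big)-12pc^2-(4c^4-2pc^2).$$
The first term on the right is divisible by 24, since $p+c^2$ is characteristic for $\gamma$. Condition (E3) with $x=c$ shows that the last term is divisible by 24, and hence also that $pc^2$ is even. So the left side is divisible by 24.

Thus (E4) holds with $\sigma'=\sigma-8k$ for some $k$. Add $k\mu$ to the class given by Proposition 11 and apply Proposition 2. This completes (i).

For (iii), suppose that $\alpha+k\mu$ has zero form and signature, where $\alpha$ is smooth. Then $\alpha$ has zero form and signature $-8k$. Integrality of the $Spin^c$ index gives $28\mid k$, so $k\mu$ is also smooth. The PL classes with zero form and signature therefore form the image of $T$, which is $T/\langle[\Sigma]\rangle$. Proposition 2 gives (iii). ∎

## 7. Proofs of the corollaries

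### Corollary B

Let $M$ be a $Z$-manifold and $M'$ a $Z_0$-manifold. Let $D$ be the boundary connected sum of $D^6$-bundles over $S^2$ with $H_2(D)=H$ and $w_2=w$. Embed $D$ in $M$ and in $M'$, with opposite orientations and inducing the identity on $H$. The sum $M\natural M'$ along the 2-skeleton is obtained by gluing the two complements.

Join $M\times I$ and $M'\times I$ by $D\times I$. This gives a bordism $W\simeq M\cup_DM'$ from $M\sqcup M'$ to $M\natural M'$. The pairs $(W,M)$ and $(W,M\natural M')$ are 5-connected.

Give $M'$ the $B$-structure induced by the natural map $B_{Z_0}\to B$. The two $B$-structures agree on $D$, since $H^3(D;\Lambda)=0$, so they extend over $W$. Hence $M\natural M'$ is a $Z$-manifold with class $[M]+[M']$.

Taking $Z=Z_0$ gives $\theta(r,w)\cong G(Z_0)$. In general, naturality of (7) shows that $\theta(r,w)$ acts through the surjection $G(Z_0)\to G(Z)$. Now apply Theorem A(ii). ∎

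### Corollary C

Here $A_Z=\Lambda$. Choose $c$ and a basis $h_0,\dots,h_s$ of $H$ so that $c_i:=c(h_i)$ is 1 for $i=0$ and 0 otherwise. Label the divided power basis of $H_*(BT)$ by monomials in the indices. For example, $ii=h_i^{[2]}$ and $ij=h_ih_j$. Write
$$[i|a]=[h_i;a,a],\qquad t_i=[i|e].$$

By §4, $J(\Lambda)$ is generated by the symbols with basis elements as arguments. The only relations are (6), symmetry of the braces $\{a,b\}$, and $2q(a)=2\{a,b\}=0$.

Relations (R0)–(R2) eliminate all generators involving $e$ except the $t_i$ and $\{e,e\}$. They also give $[h_i;a,e]=\ell_{h_i}(a)$. The remaining relations are indexed by pairs $(u;a)$, where $u$ is a cubic monomial and $a$ is a quadratic monomial or $e$:
$$\sum_{i\mid u}[h_i;u/i,a]=\begin{cases}c_i\{a,a\},&u=iii,\\ \{ij,a\}+c_i[j|a]+c_j[i|a],&u=iij,\\0,&u=ijk.\end{cases}$$
Different letters denote different indices.

Form a graph whose vertices are the relations $(u;a)$ with $a\neq e$. For each index $i$ and each unordered pair $a\ne b$ of quadratic monomials, join $(ia;b)$ to $(ib;a)$. By (6), this edge corresponds to a single generator $[h_i;a,b]$. It occurs only in those two relations, with opposite signs.

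The components of the graph correspond to the quintic monomials $ua$, because the disjointness graph on the 2-element subsets of a 5-element set is connected. Eliminate the edges of a spanning forest. The other edges generate a free summand. With $n=\binom{r+1}2$, its rank is
$$r\binom n2-n\binom{r+2}3+\binom{r+4}5=6\binom{r+2}5.$$

The complementary summand is finite. Its relations are the $(u;e)$ and, for each quintic monomial, the sum of the relations in that component. In such a sum, each edge contributes $c_i\{a,b\}$. This presentation splits according to the set of nonzero indices that occur. Below, $i,j,k$ are distinct and nonzero.

*No nonzero index.* The relation $0^5$ is $[0|00]=\{00,00\}$, so both elements vanish by (6). Then $(000;e)$ gives $q(00)=\{e,e\}=2t_0$. This leaves $\mathbb Z/4$, generated by $t_0$.

*One index.* The relations $i^5$, $0i^4$ and $0^4i$ give
$$[i|ii]=0,\qquad[0|ii]=\{0i,ii\},\qquad\{0i,0i\}=0.$$
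Doubling the second gives $\{ii,ii\}=0$. The relations $0^3i^2$, $(00i;e)$ and $(0ii;e)$ eliminate $[0|0i]$, $q(0i)$ and $q(ii)$. The relations $0^2i^3$ and $(iii;e)$ are redundant. This leaves $(\mathbb Z/2)^6$, with basis
$$t_i,\quad [i|00],\quad [i|0i],\quad \{00,0i\},\quad \{00,ii\},\quad \{0i,ii\}.$$

*Two indices.* The relations $i^4j$, $i^3j^2$ and $0i^3j$ give
$$[j|ii]=\{ii,ij\},\qquad[i|ij]=\{ii,ij\}+\{ij,ij\},\qquad\{ij,ij\}=0,$$
and likewise with $i$ and $j$ exchanged. Each of $0^3ij$, $0^2i^2j$ and $0^2ij^2$ then gives
$$[i|0j]+[j|0i]=\{00,ij\}+\{0i,0j\}.$$
The relations $0i^2j^2$ and $(0ij;e)$ eliminate $[0|ij]$ and $q(ij)$. The relations $(iij;e)$ and $(ijj;e)$ are redundant. This leaves $(\mathbb Z/2)^{10}$, generated by nine braces and $[i|0j]$.

*Three indices.* The relation $i^2j^2k$ gives
$$[k|ij]=\{ij,ik\}+\{ij,jk\}+\{ii,jk\}+\{jj,ik\}.$$
The relations $i^3jk$, $0^2ijk$ and $(ijk;e)$ are then redundant. Each relation of type $0i^2jk$ says that the sum of all nine braces is zero. This leaves $(\mathbb Z/2)^8$.

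*Four or five indices.* With four indices there are three braces, and every relation says that their sum is zero. This leaves $(\mathbb Z/2)^2$. With five indices there are no generators. ∎

The same calculation with $c=0$ has no special index $0$. It gives $1,3,5,6,2$ copies of $\mathbb Z/2$ for $0,1,2,3,4$ indices. This independently recovers Nagy's formula (1).

### Corollary D

Let $h$ be dual to $x$, and write $g=h^{[2]}$ and $[a,b]=[h;a,b]$. Since $h^{[3]}$ generates $H_6(BT)$, only (R0)–(R3) for this $h$ are needed.

(1) Relation (R2) gives $q(a)=[e,a]-[a,a]$. So the brackets generate $G(Z)$, and $2[e,a]=\{a,a\}$. Then (R1) gives $[a,e]=[e,a]$, and (R3) gives $[g,a]=2[e,a]$.

Put $t=[e,e]$, and define $\pi\colon\Lambda\to\mathbb Z$ by $\pi(e)=1$ and $\pi(g)=2$. We obtain $4t=0$ and $[a,b]=\pi(a)\pi(b)t$. Since $\pi(j\varphi)=\varphi(p+2x^2)$, it follows that $nt=0$.

Conversely, the assignments $[a,b]\mapsto\pi(a)\pi(b)$ and $q(a)\mapsto\pi(a)-\pi(a)^2$ are well defined in $\mathbb Z/n$ and satisfy all the relations. So $G(Z)\cong\mathbb Z/n$. Finally, $\{e,e\}=2t$ is nonzero exactly when $n=4$, which means $p_1\equiv5x^2\pmod8$.

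(2) For $c=0$, none of the required relations involves both a bracket and $q$. So $\{e,e\}\ne0$ exactly when there is a function $q\colon A_Z\to\mathbb Z/2$ with biadditive polarisation that satisfies (R0), (R1) and $\{e,e\}=1$.

Given such a function, the homomorphism $a\mapsto\{a,a\}=q(2a)$ kills all elements of order 2, so it lifts to $\mathbb Z/4$. After a change of sign if necessary, we get $\pi\colon A_Z\to\mathbb Z/4$ with $\pi(e)=1$. Conversely, such a $\pi$ gives the function $q(a)=\binom{\pi(a)}2$. By the definition of $A_Z$, such a $\pi$ exists exactly when $p\in\mathbb Zx^2+4P$.

Now let $M$ be a complete intersection. Its diffeomorphism type depends only on its multidegree, so we may choose real equations. Complex conjugation then preserves the orientation and sends $x$ to $-x$. Any orientation-preserving diffeomorphism $M\#\Sigma\to M$ can therefore be adjusted to preserve $x$. By Remark 4 and Theorem A(ii), such a diffeomorphism exists if and only if $\{e,e\}=0$.

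Finally, $p_1(M)$ is a multiple of $x^2$, and $x^2$ is primitive by the Lefschetz theorem. So $p\in\mathbb Zx^2$, and the last statement follows from (1) and (2). ∎
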